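\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zs}{\mathbb Z^d_*}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\kD}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\hg}{\hat g}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{Averaged and almost sure functional central limit theorems\\ for a tagged particle in asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a tagged particle in the simple exclusion process on $\Z^d$ in equilibrium, with bounded jumps of nonzero mean. We prove an invariance principle with a nondegenerate diffusion matrix in dimension two, and in dimension one when jumps are not restricted to nearest neighbors. These are the cases left open by the work of Kipnis, Kipnis--Varadhan, Varadhan and Sethuraman--Varadhan--Yau. In every dimension $d\ge2$ the invariance principle also holds for almost every initial configuration. The proofs track the martingale increments of quenched expectations along the levels of the lattice. These increments travel away from the tagged particle at a positive speed. For $d\ge2$ they also spread sideways, and this makes the quenched mean subdiffusive.
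\end{abstract}

\noindent\emph{AMS subject classifications:} 60K35, 60K37, 60F17.\\
\emph{Keywords:} exclusion process, tagged particle, invariance principle, environment process, quenched mean.

\section{Introduction and main results}

This paper proves the functional central limit theorem (CLT) for a tagged particle in the asymmetric simple exclusion process, in the low dimensions where it was missing. The model is as follows. Particles occupy sites of $\Z^d$, at most one per site. At rate one each particle picks a vector $z$ from a probability distribution $p$ with $p(0)=0$. It jumps by $z$ if the target site is vacant. One particle starts at the origin and is tagged. Its position at time $t$ is $X_t$.

Put $\Zs=\Z^d\setminus\{0\}$ and $\Omega=\{0,1\}^{\Zs}$. Let $\xi_t(x)$ be the occupation variable of the site $X_t+x$ at time $t$. The \emph{environment process} $(\xi_t)$ is a Markov process on $\Omega$. Fix $0<\rho<1$ and let $\nu$ be the Bernoulli product measure of density $\rho$ on $\Omega$. The law $P^\xi$ of the system started from $\xi_0=\xi$ is called \emph{quenched}, and $P=\int P^\xi\,\nu(d\xi)$ is called \emph{averaged}. The corresponding expectations are $E^\xi$ and $E$.

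We make three assumptions on $p$.

\medskip\noindent\textsc{Hypothesis (S).} \emph{The support of $p$ is finite.}

\medskip\noindent\textsc{Hypothesis (D).} \emph{The drift $m=\sum_z z\,p(z)$ is not zero.}

\medskip\noindent\textsc{Hypothesis (R).} \emph{The set $\cJ=\{z:p(z)+p(-z)>0\}$ generates the group $\Z^d$. If $d=1$ then $\cJ\ne\{-1,1\}$.}

\medskip
The measure $\nu$ is invariant for the environment process, so $E(X_t)=tv$ with $v=(1-\rho)m$. Saada \cite{Saa} proved that $X_t/t\to v$. Define
\[
B_T(t)=\frac{X_{Tt}-Ttv}{\sqrt T},\qquad t\ge0,
\]
as a random element of the Skorohod space $D_{\mathbb R^d}[0,\infty)$. There are two main results.

\begin{theorem}\label{averaged}
Let $d\ge1$ and assume {\rm(S)}, {\rm(D)} and {\rm(R)}. Under $P$, as $T\to\infty$, $B_T$ converges weakly to a Brownian motion with a positive definite diffusion matrix $\kD$. All moments of $B_T(1)$ converge, and $\operatorname{Cov}(X_t)=t\kD+O(1)$.
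\end{theorem}

\begin{theorem}\label{quenched}
Let $d\ge2$ and assume {\rm(S)}, {\rm(D)} and {\rm(R)}. There exist $\delta>0$ and $C<\infty$ such that
\begin{equation}\label{subdiff}
\int\bigl|E^\xi(X_t)-tv\bigr|^2\,\nu(d\xi)\le Ct^{1-2\delta}\qquad\text{for all }t\ge1.
\end{equation}
For $\nu$-almost every $\xi$, the law of $B_T$ under $P^\xi$ converges weakly to the law of the Brownian motion of Theorem \ref{averaged}.
\end{theorem}

The matrix $\kD$ is given in \eqref{defD}. We make no attempt to optimize $\delta$.

Hypothesis (D) drives the proof. Density fluctuations travel with velocity $(1-2\rho)m$, while the tagged particle has velocity $(1-\rho)m$. So the particle keeps meeting parts of the initial configuration that it has not yet seen, at the relative speed $\rho|m|$. Hypothesis (R) lets other particles get past the tagged one. Among irreducible jump laws it excludes only the nearest-neighbor case on $\Z$, which was settled in \cite{Kip}. The restriction $d\ge2$ in Theorem \ref{quenched} is necessary, see Remark \ref{dim1}.

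\medskip
The tagged particle problem goes back to Spitzer \cite{Spi}. The books \cite{Lig99,KLO} survey it. Three lines of work are relevant here.

(i) For nearest-neighbor jumps on $\Z$ the particles keep their order. Arratia \cite{Arr} found fluctuations of order $t^{1/4}$ in the symmetric case. Kipnis \cite{Kip} proved the CLT in the asymmetric case.

(ii) In the other cases the averaged invariance principle has been approached by martingale approximation. It is due to Kipnis and Varadhan \cite{KV} for symmetric $p$, to Varadhan \cite{Var} for $m=0$, and to Sethuraman, Varadhan and Yau \cite{SVY} for $m\neq0$ and $d\ge3$. The last proof relies on the transience of the symmetrized walk. For $m\ne0$ and $d\le2$ the closest result is that of Sethuraman \cite{Set}, who bounded the variance at the diffusive order by resolvent methods. To our knowledge the CLT in these cases has remained open, and Theorem \ref{quenched} is new in every dimension $d\ge2$. Motion relative to the density fluctuations has been exploited before, for occupation times in \cite{SS,Ber} and for passive walks on one-dimensional particle systems in \cite{HKT,CP}.

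(iii) Our starting point is the work of Rassoul-Agha and Sepp\"al\"ainen \cite{RS} on ballistic random walk in a static random environment. They order the sites by their level in the direction of transience and split the quenched mean into martingale increments along this order, a device also used in \cite{BS}. They show that the quenched mean is subdiffusive and deduce an almost sure CLT by way of \cite{MW,DL}. We follow this plan, with the initial configuration as the environment. In \cite{RS} the increments are bounded through regeneration times and intersections of two walks. We have no regeneration times, and derive a differential inequality for a weighted sum of the squared increments instead. Its main error term comes from two points of a Walsh set that lie together near the top level. This term takes the place of the intersections.

Several other tools are borrowed. The Walsh expansion of the generator comes from \cite{LY,SVY}. Conjugation by exponential weights comes from \cite{CT,Dav}, and the use of a commutator of definite sign from \cite{Mou}. We also use a one-block estimate in the manner of \cite{GPV}.

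\section{Preliminaries for the proof}\label{prelim}

Hypotheses (S), (D) and (R) are in force from now on. We write $\nu(f)$ for the mean of $f$, and $\ip fg$ and $\norm f$ for the inner product and norm of $L^2(\nu)$. Constants $C,c>0$ may change between occurrences. They may depend on $p$, $\rho$ and the direction $\ell$ introduced below, of which we use only four values. Put
\[
\sigma(z)=\tfrac12\bigl(p(z)+p(-z)\bigr),\qquad \alpha(z)=\tfrac12\bigl(p(z)-p(-z)\bigr),\qquad \chi=\rho(1-\rho).
\]
A \emph{bond} is an unordered pair $\{x,y\}\subset\Zs$ with $y-x\in\cJ$.

For $x,y\in\Zs$ let $\nabla_{xy}u(\xi)=u(\xi^{xy})-u(\xi)$, where $\xi^{xy}$ is $\xi$ with the values at $x$ and $y$ exchanged. Let $\Theta_zu(\xi)=u(\xi')$, where $\xi'(y)=\xi(y+z)$ for $y\ne-z$ and $\xi'(-z)=\xi(z)$. Then $\Theta_z$ is unitary with inverse $\Theta_{-z}$. The environment process has semigroup $P_t$ and generator
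\begin{equation}\label{gen}
Lu=\sum_{x,y\in\Zs}p(y-x)\xi(x)(1-\xi(y))\nabla_{xy}u+\sum_zp(z)(1-\xi(z))(\Theta_zu-u).
\end{equation}
We use the following standard facts \cite[Chapter 6]{KLO}. The measure $\nu$ is invariant. The adjoint $P_t^*$ is the semigroup of the \emph{reversed} model, whose jump law is $p(-\,\cdot\,)$. For local $u$ we have $\ip u{Lu}=-\cD(u)$, where
\[
\cD(u)=\frac12\sum_{\text{bonds}}\sigma(y-x)\norm{\nabla_{xy}u}^2+\frac12\sum_zp(z)\norm{(1-\xi(z))(\Theta_zu-u)}^2 .
\]

Let $\cC$ be the space of continuous functions on $\Omega$ whose oscillations in the individual coordinates are summable. The first sum in \eqref{gen} is covered by \cite[Theorem I.3.9]{Lig85}. The second is a bounded operator on both $C(\Omega)$ and $\cC$. Hence $P_t\cC\subset\cC$, and $\frac d{dt}P_tu=LP_tu$ in the supremum norm for $u\in\cC$. The conditional expectations $u_k$ of $u\in\cC$ on growing cubes satisfy $\norm{u_k}_\infty\le\norm u_\infty$, and $u_k\to u$ and $Lu_k\to Lu$ uniformly. So our inequalities for $L$ extend from local functions to $\cC$, with Fatou's lemma applied to $\cD$. In particular
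\begin{equation}\label{energy}
\tfrac d{dt}\norm{P_tu}^2\le-2\cD(P_tu),\qquad u\in\cC.
\end{equation}

Let $r_0=2\max_{z\in\cJ}|z|$. If $z,z'\in\cJ$ and $z'\neq\pm z$, then $z,\,z+z',\,z'$ is a path of bonds. By (R), any two points of $\cJ$ are therefore joined by a path of at most four bonds inside $\{0<|x|\le r_0\}$. We call such a path a \emph{detour}. Composing the exchanges along it gives
\begin{equation}\label{detour}
\norm{\nabla_{zz'}u}^2\le C\sum_{\text{bonds}}\norm{\nabla_{xy}u}^2\le C\cD(u),\qquad z,z'\in\cJ.
\end{equation}

Put $e_x=(\xi(x)-\rho)/\sqrt\chi$ and $e_A=\prod_{x\in A}e_x$ for finite $A\subset\Zs$. These functions form an orthonormal basis. With $\hat u(A)=\ip u{e_A}$,
\begin{equation}\label{walsh}
\tfrac12\norm{\nabla_{xy}u}^2=\sum_{A\not\ni x,y}\bigl(\hat u(A\cup\{x\})-\hat u(A\cup\{y\})\bigr)^2 .
\end{equation}

Fix a unit vector $\ell$. The \emph{level} of a site $x$ is $x\cdot\ell$. Let
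\[
R(A)=R_\ell(A)=\max_{x\in A}x\cdot\ell,\qquad R(\emptyset)=-\infty .
\]
For a function $\phi$ on $[-\infty,\infty)$, let $\phi(R)$ be the operator $e_A\mapsto\phi(R(A))e_A$. The operator $\one\{R\le r\}$ is conditional expectation given the occupation variables on levels at most $r$. Thus $r\mapsto\one\{R\le r\}u$ is the martingale along levels used in \cite{RS}, and $\phi(R)$ reweights its increments. All such operators commute with each other, also for different directions. They have three further properties.

\smallskip
(L1) If $\phi$ is constant on $[-\infty,r]$, then $\phi(R)$ commutes with every operator that acts only on finitely many coordinates of level at most $r$.

(L2) For local $u$, $\norm{\phi(R)u}_\infty\le(\sup|\phi|+\text{total variation of }\phi)\norm u_\infty$.

(L3) If $\phi$ is constant on $[-\infty,2r_0]$ and $z\in\cJ$, then $\Theta_z\phi(R)=\phi(R-z\cdot\ell)\Theta_z$.

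\smallskip\noindent
For (L1), note that $\phi(R(A))$ depends only on the points of $A$ above level $r$. For (L2), sum by parts and use that conditional expectations contract the supremum norm. For (L3), note that $\Theta_ze_A=e_{A'}$, where $A'$ is the image of $A$ under the map $y\mapsto y+z$, $-z\mapsto z$. If $R(A)>r_0/2$ then $R(A')=R(A)+z\cdot\ell$. Otherwise both $R(A)$ and $R(A')-z\cdot\ell$ are at most $2r_0$.

\medskip
The proofs are organized as follows.

(i) Section \ref{basic} bounds the weight carried by certain thin families of sets. Section \ref{weighted} uses this and the computation in Appendix \ref{twosite} to prove the weighted inequality on which everything else rests.

(ii) Section \ref{location} shows that the martingale increments of $P_tf$ in the direction of $m$ sit near level $\rho|m|t$. It follows that the jumps of $X$ decorrelate rapidly, and Section \ref{avsec} deduces Theorem \ref{averaged}.

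(iii) By (ii), contributions to the quenched mean from different time intervals are nearly orthogonal. When $d\ge2$, the later contributions are also damped by diffusion in a direction orthogonal to $m$. This gives \eqref{subdiff} in Section \ref{meansec} and the almost sure CLT in Section \ref{qsec}.

\section{Basic estimates}\label{basic}

Fix $\ell$ and choose $z_0\in\cJ$ with $z_0\cdot\ell>0$. In each nonempty finite set $B$ select a point $y$ of maximal level. Put $B_0=B$. For $j\ge1$ let $B_j$ be $B$ with $y$ moved to the $j$th nonzero term of the sequence $y+z_0,y+2z_0,\dots$. By the Schwarz inequality, for $k\ge1$,
\begin{equation}\label{move}
\hg(B)^2\le\frac2k\sum_{j=k+1}^{2k}\hg(B_j)^2+4k\sum_{j=1}^{2k}\bigl(\hg(B_j)-\hg(B_{j-1})\bigr)^2 .
\end{equation}

For $j\ge1$ the moved point is the unique highest point of $B_j$. Hence $B_j$ determines $B_{j-1}$, and the pair $(B_j,j)$ determines $B$. The sets $B_{j-1}$ and $B_j$ differ by a move along a bond or by a move from $-z_0$ to $z_0$. Say that a family $\mathcal S$ has \emph{multiplicity} at most $M$ if no set equals $B_j$ for more than $M$ pairs $(B,j)$ with $B\in\mathcal S$ and $j\geq 1$. In that case \eqref{detour} and \eqref{walsh} give
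\begin{equation}\label{move2}
\sum_{B\in\mathcal S}\sum_{j\ge1}\bigl(\hg(B_j)-\hg(B_{j-1})\bigr)^2\le CM\cD(g).
\end{equation}

\begin{lemma}\label{window}
For $g\in L^2(\nu)$, $K\ge1$ and $0<\e\le1$,
\[
\norm{\one\{|R|\le K\}g}^2\le\e\norm{\one\{R>K\}g}^2+C\e^{-1}K^2\cD(g).
\]
\end{lemma}

\begin{proof}
If $|R(B)|\le K$, then $jz_0\cdot\ell$ is within $K+r_0$ of $R(B_j)$. So this family has multiplicity at most $M=CK$. Take $k=\lceil C'K/\e\rceil$, with $C'$ so large that $2M/k\le\e$ and $kz_0\cdot\ell>2K$. Sum \eqref{move} over the family and use \eqref{move2}.
\end{proof}

Next we define the weights. Given $0<\theta\le1$ and $\Lambda\ge1$, put $N=\Lambda/\theta$ and
\[
h(r)=\Lambda\bigl(1-e^{-(r-3r_0)^+/N}\bigr),\qquad b(r)=\theta e^{-r/N}\one\{r>2r_0\}.
\]
Note that $h(r)\le\theta r^+$, $b\le\theta$ and $1/N\le\theta$. Uniformly in $|t|\le r_0$,
\begin{equation}\label{hb}
|h(r)-h(r-t)|\le Cb(r)\ \text{ for all }r,\qquad h(r)-h(r-t)=tb(r)(1+O(\theta))\ \text{ for }r>4r_0 .
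\end{equation}
Call $A$ \emph{regular} if $R(A)>4r_0$ and exactly one point of $A$ has level at least $R(A)-r_0$. Put
\[
Q(g)=\sum_Ab(R(A))\hg(A)^2,\qquad Q'(g)=\sum_{A\text{ not regular}}b(R(A))\hg(A)^2 .
\]

\begin{lemma}\label{crowded}
For integers $1\le k\le1/\theta$ we have $Q'(g)\le Ck^{-1}Q(g)+Ck\theta\,\cD(g)$.
\end{lemma}

\begin{proof}
Let $B$ be a set that is not regular and has $R(B)>2r_0$. Either $R(B)\in(2r_0,4r_0]$, or $R(B)$ is within $r_0$ of $R(B\setminus\{y\})$. Since $B_j$ determines $B\setminus\{y\}$, it leaves a bounded number of possible values for $j$. So these sets form a family of bounded multiplicity. For $j\le2k\le2N$ we have $b(R(B))\le Cb(R(B_j))$. Multiply \eqref{move} by $b(R(B))$ and sum.
\end{proof}

\section{A weighted inequality for the martingale increments}\label{weighted}

\begin{proposition}\label{main}
Let $\iota\in\{-1,1\}$, $H=\iota h(R)$, $u\in\cC$ and $g=e^Hu$.
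\begin{enumerate}
\item[{\rm(a)}] For each $\e>0$ there exists $c(\e)>0$ such that, if $\theta\Lambda\le c(\e)$, then
\[
\ip{e^{2H}u}{Lu}\le-\tfrac12\cD(g)+(\iota\rho\,m\cdot\ell+\e)\,Q(g)+e^{-3\Lambda}\norm u_\infty^2 .
\]
\item[{\rm(b)}] There exists $\theta_0>0$ such that, if $m\cdot\ell=0$ and $\theta\le\theta_0$, then for all $\Lambda\ge1$
\[
\ip{e^{2H}u}{Lu}\le C\theta^2\norm g^2 .
\]
\end{enumerate}
\end{proposition}

When $u=P_tf$, the left-hand side equals $\frac12\frac d{dt}\norm{e^HP_tf}^2$.

\begin{proof}
We may assume that $u$ is local. Then $g$ is local too. Write $\mu=m\cdot\ell$, drop the argument $g$ from $Q$, $Q'$ and $\cD$, and put
\[
\Gamma=\theta Q+Q'+\sqrt{\theta Q\cD}.
\]
We have
\begin{equation}\label{split}
\ip{e^{2H}u}{Lu}=\ip g{e^HLe^{-H}g}=-\cD+I_1+I_2,
\end{equation}
where $I_1$ and $I_2$ are the contributions of the two sums in \eqref{gen} to $\ip g{(e^HLe^{-H}-L)g}$.

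\medskip
\textbf{Step 1.} Jumps of the other particles.

Consider triples $(A,x,y)$ in which $\{x,y\}$ is a bond, $x\cdot\ell<y\cdot\ell$ and $x,y\notin A$. Write $B=A\cup\{y\}$ and $z=y-x$, and put
\[
g_x=\hg(A\cup\{x\}),\quad g_y=\hg(B),\quad g_{xy}=\hg(B\cup\{x\}),\quad \gamma=\iota h(R(B))-\iota h(R(A\cup\{x\})).
\]
Appendix \ref{twosite} shows that
\begin{equation}\label{I1}
I_1=\sum_{(A,x,y)}\Bigl\{2\sigma(z)(\cosh\gamma-1)g_xg_y-2\alpha(z)\sinh\gamma\;g_x\bigl[(1-2\rho)g_y-2\sqrt\chi\,g_{xy}\bigr]\Bigr\}.
\end{equation}

A term vanishes unless $y$ is the unique highest point of $B$. We keep only such triples. By \eqref{hb}, $|\gamma|\le Cb$, where $b=b(R(B))$. Each set occurs as $B$ in at most $|\cJ|$ triples. The set $B\cup\{x\}$ is not regular, has the same top level as $B$, and also occurs in at most $|\cJ|$ triples. Therefore
\[
\sum b\,g_y^2\le CQ,\qquad\sum b\,g_{xy}^2\le CQ',\qquad\sum(g_x-g_y)^2\le C\cD .
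\]
By the Schwarz inequality, each of the following changes alters \eqref{I1} by $O(\Gamma)$: replacing $g_x$ by $g_y$, dropping the terms with $\cosh\gamma-1$, and dropping the triples in which $B$ is not regular.

If $B$ is regular with highest point $y$, then every $z\in\cJ$ with $z\cdot\ell>0$ gives one triple. By \eqref{hb}, $\sinh\gamma=\iota(z\cdot\ell)\,b\,(1+O(\theta))$. Also $\sum_{z\cdot\ell>0}\alpha(z)\,z\cdot\ell=\mu/2$.

Next we replace $g_{xy}=\hg(B\cup\{y-z\})$ by $\hg(B\cup\{y-z_0\})$. Let $x'$ run through a detour from $z$ to $z_0$. The site $y-x'$ avoids both $B$ and the origin, because $B$ is regular. The points $y$ and $y-x'$ are the two highest points of $B\cup\{y-x'\}$, so this set arises from at most two regular sets $B$. By \eqref{walsh},
\[
\sum_{B\text{ regular}}\bigl(\hg(B\cup\{y-z\})-\hg(B\cup\{y-z_0\})\bigr)^2\le C\cD .
\]
Thus this replacement also costs $O(\Gamma)$. We arrive at
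\begin{align}
I_1&=-\iota(1-2\rho)\mu Q+2\iota\sqrt\chi\,\mu\sum_{B\text{ regular}}b\,\hg(B)\,\hg(B\cup\{y-z_0\})+O(\Gamma)\notag\\
&=-\iota(1-2\rho)\mu Q+O\bigl(|\mu|\sqrt{QQ'}+\Gamma\bigr).\label{I1b}
\end{align}

\medskip
\textbf{Step 2.} Jumps of the tagged particle.

By (L3),
\begin{equation}\label{conjshift}
e^H\Theta_ze^{-H}=(1+G_z(R))\Theta_z,\qquad G_z(r)=e^{\iota h(r)-\iota h(r-z\cdot\ell)}-1 .
\end{equation}
By (L1), multiplication by $1-\xi(z)$ commutes with $e^H$ and with $G_z(R)$. Hence
\[
I_2=\sum_zp(z)\,\ip{G_z(R)g}{(1-\xi(z))\Theta_zg}.
\]
Since $|G_z|\le Cb$, we have $\norm{G_z(R)g}^2\le C\theta Q$. So replacing $\Theta_zg$ by $g$ costs $O(\sqrt{\theta Q\cD})$. By \eqref{hb},
\[
|G_z(r)-\iota(z\cdot\ell)b(r)|\le Cb(r)\bigl(\theta+\one\{r\le4r_0\}\bigr).
\]
Together with (L1), this shows that replacing $G_z$ by $\iota(z\cdot\ell)b$ costs $O(\theta Q+Q')$. Put $w=b(R)^{1/2}g$, so that $\norm w^2=Q$. One more use of (L1) gives
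\[
I_2=\iota\sum_zp(z)(z\cdot\ell)\,\nu\bigl((1-\xi(z))w^2\bigr)+O(\Gamma).
\]

Let $x$ and $y$ have levels at most $2r_0$. Exchanging $\xi(x)$ and $\xi(y)$ under $\nu$ and using (L1), we get
\begin{equation}\label{ibp}
\bigl|\nu\bigl((\xi(x)-\xi(y))w^2\bigr)\bigr|\le\norm w\,\norm{\nabla_{xy}w}\le\sqrt{\theta Q}\,\norm{\nabla_{xy}g}.
\end{equation}
By \eqref{detour} we may therefore replace each $\xi(z)$ by $\xi(-z_0)$, at cost $O(\Gamma)$.

Let $\bar\xi$ be the average of $\xi(-z_0),\dots,\xi(-nz_0)$. Summing \eqref{ibp} along this path of bonds gives
\[
\bigl|\nu\bigl((\xi(-z_0)-\bar\xi)w^2\bigr)\bigr|\le C\sqrt{n\theta Q\cD}.
\]
Hoeffding's inequality gives $\nu(|\bar\xi-\rho|w^2)\le\e Q+2e^{-2\e^2n}\norm w_\infty^2$. By (L2), $\norm w_\infty\le C\sqrt\theta\,e^\Lambda\norm u_\infty$. Thus for all $\e>0$ and $n\ge1$,
\begin{equation}\label{I2}
I_2=\iota(1-\rho)\mu Q+O(\Gamma)+|\mu|\,O\bigl(\e Q+\sqrt{n\theta Q\cD}+\theta e^{2\Lambda-2\e^2n}\norm u_\infty^2\bigr).
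\end{equation}

\medskip
\textbf{Step 3.} Collecting the bounds.

The leading terms of \eqref{I1b} and \eqref{I2} add up to $\iota\rho\mu Q$.

For (a), we may assume $\e<1$. Take $k=\lceil\e^{-2}\rceil$ in Lemma \ref{crowded}, and $n=\lceil3\Lambda/\e^2\rceil$. Use
\[
\sqrt{QQ'}\le\e Q+Q'/\e,\qquad \sqrt{n\theta Q\cD}\le\e Q+n\theta\cD/\e .
\]
The errors then add up to at most
\[
C(\e+\theta)Q+C\e^{-3}\theta\Lambda\,\cD+C\theta e^{-4\Lambda}\norm u_\infty^2 .
\]
Insert this in \eqref{split}, take $\theta\Lambda$ small and rename $\e$.

For (b), the only error is $O(\Gamma)$. For a small constant $c_0$ and $\theta\le c_0$, take $k=\lfloor c_0/\theta\rfloor$ in Lemma \ref{crowded}. This gives $\Gamma\le Cc_0\cD+Cc_0^{-1}\theta Q$. Fix $c_0$ so that the multiple of $\cD$ is absorbed by the term $-\cD$ in \eqref{split}. Finally, $Q\le\theta\norm g^2$.
\end{proof}

\section{Location of the martingale increments}\label{location}

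Let $R_+$ and $R_-$ be the top levels in the directions $m/|m|$ and $-m/|m|$. Put $c_*=\rho|m|$ and
\[
J_zu=p(z)(1-\xi(z))\Theta_zu .
\]
A \emph{word} of length $k$ is the function obtained by applying to the constant $1$ a product of $k$ operators, each of the form $J_z$ or $P_s$. Its \emph{duration} is the sum of the times $s$. Words belong to $\cC$ and take values in $[0,1]$. Constants in this section may depend on $k$ and $\e$. It suffices to prove each estimate for large $t$.

First we show that words hardly depend on the configuration far behind the tagged particle.

\begin{lemma}\label{rear}
If $t\ge1$ and $f$ is a word of length at most $k$ and duration at most $2t^2$, then
\[
\norm{\one\{R_->2t^{3/8}\}f}\le C\exp(-\tfrac12t^{1/8}).
\]
\end{lemma}

\begin{proof}
Take $\ell=-m/|m|$, $\iota=1$, $\Lambda=t^{1/8}$ and $\theta=\Lambda^{-2}$. Then $N=t^{3/8}$ and $\theta\Lambda\to0$. Proposition \ref{main}(a) with $\e=c_*$ gives
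\[
\norm{e^HP_su}^2\le\norm{e^Hu}^2+2se^{-3\Lambda}\qquad\text{for }u\in\cC\text{ with }|u|\le1 .
\]
By (L1) and \eqref{conjshift}, $\norm{e^HJ_zu}\le C\norm{e^Hu}$. Since $e^H1=1$, it follows that $\norm{e^Hf}\le C$. Finally, $h(r)\ge\Lambda/2$ for $r>2N$ when $t$ is large.
\end{proof}

\begin{proposition}\label{front}
Let $\e>0$ and $t\ge1$. If $f$ is a word of length at most $k$ and duration at most $t^2$, then
\begin{equation}\label{lower}
\norm{\one\{R_+\le(c_*-\e)t\}(P_tf-\nu(f))}\le Ce^{-ct^{1/10}}.
\end{equation}
For $z\in\cJ$ we also have
\begin{equation}\label{upper}
\norm{\one\{R_+\ge(c_*+\e)t\}P_tJ_z1}\le Ce^{-ct^{1/10}}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\e<c_*$. Take $\ell=m/|m|$, $\theta=t^{-9/10}$ and $\Lambda=t^{3/20}$. Then $N=t^{21/20}$, $\theta\Lambda\to0$ and $\theta t=t^{1/10}$. Let $\e'>0$ be small.

For \eqref{lower}, take $\iota=-1$ and put $g_s=e^H(P_sf-\nu(f))$ for $0\le s\le t$. By Proposition \ref{main}(a),
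\begin{equation}\label{ode}
\tfrac12\tfrac d{ds}\norm{g_s}^2\le-\tfrac12\cD(g_s)-(c_*-\e')Q(g_s)+e^{-3\Lambda}.
\end{equation}
We bound $Q(g_s)$ from below. Let $K=2t^{3/8}$. The coefficient $\hg_s(\emptyset)$ vanishes. We split the nonempty sets into four classes.
\begin{itemize}
\item Sets with $R_+<-K$ have $R_->K$. By Lemma \ref{rear} applied to $P_sf$, they contribute at most $Ce^{-t^{1/8}}$ to $\norm{g_s}^2$.
\item By Lemma \ref{window}, sets with $|R_+|\le K$ contribute at most $\e'\norm{g_s}^2+CK^2\cD(g_s)/\e'$.
\item Sets with $R_+>\e'N$ contribute at most $e^{-2h(\e'N)}\le e^{-\e'\Lambda}$.
\item On the remaining sets, $b(R_+)\ge(1-\e')\theta$.
\end{itemize}
Consequently
\[
Q(g_s)\ge(1-\e')^2\theta\norm{g_s}^2-C\theta K^2\cD(g_s)/\e'-Ce^{-t^{1/8}}.
\]
Since $\theta K^2\to0$, the term with $\cD$ is absorbed in \eqref{ode}. For $\e'$ small and $t$ large we obtain
\[
\tfrac d{ds}\norm{g_s}^2\le-2(c_*-\e/2)\theta\norm{g_s}^2+Ce^{-t^{1/8}}.
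\]
Hence $\norm{g_t}\le C\exp\{-(c_*-\e/2)\theta t\}$. Now \eqref{lower} follows from $h(r)\le\theta r^+$.

For \eqref{upper}, take $\iota=1$ and $g_s=e^HP_sJ_z1$. Then $\norm{g_0}\le1$. Proposition \ref{main}(a) and $Q(g_s)\le\theta\norm{g_s}^2$ give $\norm{g_t}\le C\exp\{(c_*+\e/2)\theta t\}$. Since $t/N\to0$, we have $h((c_*+\e)t)=(c_*+\e+o(1))\theta t$. This proves \eqref{upper}.
\end{proof}

\section{The averaged invariance principle}\label{avsec}

We apply the cumulant method for point processes with clustering correlations, as in \cite{Mal,BYY}. Under $P$, the times and values of the jumps of $X$ form a stationary marked point process. By the Markov property, its correlation function at times $t_1<\dots<t_k$ and marks $z_1,\dots,z_k$ is
\[
\varrho_k=\nu\bigl(J_{z_1}P_{t_2-t_1}J_{z_2}\cdots P_{t_k-t_{k-1}}J_{z_k}1\bigr).
\]
For $S\subset\{1,\dots,k\}$ let $\varrho(S)$ be the correlation function of the points indexed by $S$. The truncated correlation function is
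\[
\kappa_k=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{S\in\pi}\varrho(S),
\]
where $\pi$ runs through the partitions of $\{1,\dots,k\}$.

\begin{lemma}\label{cluster}
For $k\ge2$ we have $|\kappa_k|\le C_k\exp\{-c_k(t_k-t_1)^{1/10}\}$.
\end{lemma}

\begin{proof}
Let $\tau=t_{i+1}-t_i$ be the largest gap. Then $\tau\ge(t_k-t_1)/k$, and we may assume $\tau\ge k$. Consider a set $S$ whose parts $S_1=S\cap[1,i]$ and $S_2=S\cap(i,k]$ are both nonempty. These parts are separated by a time $t\ge\tau$, and each has duration at most $k\tau\le t^2$.

The adjoint $J_z^*=p(z)(1-\xi(-z))\Theta_{-z}$ is a jump operator of the reversed model. Therefore
\[
\varrho(S)-\varrho(S_1)\varrho(S_2)=\ip{f_1}{P_tf_2-\nu(f_2)},
\]
where $f_2$ is a word and $f_1$ is a word of the reversed model. That model has drift $-m$, so Lemma \ref{rear} bounds $\norm{\one\{R_+>c_*t/2\}f_1}$. Estimate \eqref{lower} bounds $\norm{\one\{R_+\le c_*t/2\}(P_tf_2-\nu(f_2))}$. Hence the difference above is $O(e^{-c\tau^{1/10}})$.

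The polynomial that defines $\kappa_k$ vanishes when $\varrho(S)=\varrho(S_1)\varrho(S_2)$ for all $S$. All its variables lie in $[0,1]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averaged}]
Let $F_1,\dots,F_k$ be bounded functions of time and mark with bounded support. The joint cumulant of the sums of $F_1,\dots,F_k$ over the points of the process is
\[
\sum_\pi\int\kappa_{|\pi|}\bigl((x_S)_{S\in\pi}\bigr)\prod_{S\in\pi}\prod_{i\in S}F_i(x_S)\,dx_S ,
\]
where $dx$ is Lebesgue measure in time and counting measure in the mark. By Lemma \ref{cluster}, coordinates of increments of $X$ over any $k$ intervals of length at most $q$ satisfy
\begin{equation}\label{cum}
|\text{joint cumulant}|\le C_kq .
\end{equation}
For $k=2$ the same formula gives $\operatorname{Cov}(X_t)=t\kD+O(1)$, where
\begin{equation}\label{defD}
\kD=(1-\rho)\sum_zp(z)zz^{\mathsf T}+\int_0^\infty\sum_{z,z'}(zz'^{\mathsf T}+z'z^{\mathsf T})\bigl[\nu(J_zP_sJ_{z'}1)-\nu(J_z1)\nu(J_{z'}1)\bigr]ds .
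\end{equation}
By stationarity, increments over disjoint intervals then have covariance $O(1)$. So the cumulants of the finite-dimensional distributions of $B_T$ converge to those of a Brownian motion with matrix $\kD$. This gives convergence of these distributions and of all their moments.

By \eqref{cum}, $E|X_q-qv|^4\le Cq^2$ for $q\ge1$. Apply M\'oricz's maximal inequality \cite[Theorem 1]{Mor} at integer times. Between integer times, the number of jumps is dominated by a Poisson variable. The result is
\begin{equation}\label{max}
E\Bigl[\sup_{t\le q}|X_t-tv|^4\Bigr]\le Cq^2,\qquad q\ge1 .
\end{equation}
Since the increments are stationary, \eqref{max} implies tightness.

It remains to show that $\kD$ is positive definite. We adapt the argument of \cite{KV}. Let $\zeta\in\mathbb R^d\setminus\{0\}$ and $F_s(\xi)=E^\xi(\zeta\cdot X_s)$. Then $\zeta\cdot X_s+F_{t-s}(\xi_s)$, $0\le s\le t$, is a martingale. Its quadratic variation gives $\operatorname{Var}(\zeta\cdot X_t)\ge\int_0^t\mathcal E(F_s)\,ds$, where
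\[
\mathcal E(F)=\sum_{\text{bonds}}\sigma(y-x)\norm{\nabla_{xy}F}^2+\sum_zp(z)\norm{(1-\xi(z))(\zeta\cdot z+\Theta_zF-F)}^2 .
\]
By (R) there is a $z$ with $p(z)>0$ and $\zeta\cdot z\neq0$. For every $F$,
\[
(1-\rho)\,\zeta\cdot z=\nu\bigl((1-\xi(z))(\zeta\cdot z+\Theta_zF-F)\bigr)-\nu\bigl((\xi(z)-\xi(-z))F\bigr).
\]
The last term is at most $\frac12\norm{\nabla_{z,-z}F}$ in absolute value. By the first inequality in \eqref{detour}, the right-hand side is at most $C\mathcal E(F)^{1/2}$ in absolute value. Hence $\inf_F\mathcal E(F)>0$, and so $\zeta^{\mathsf T}\kD\zeta>0$.
\end{proof}

\section{Bound on the quenched mean}\label{meansec}

Let $d\ge2$. The centered quenched mean is
\[
U_t(\xi)=E^\xi(X_t)-tv=\int_0^tP_sV(\xi)\,ds,\qquad V=\sum_zz\,\bigl(J_z1-\nu(J_z1)\bigr).
\]
We prove \eqref{subdiff} one coordinate at a time, so in this section $U_t$ and $V$ are treated as scalars.

Fix a unit vector $\ell$ with $\ell\cdot m=0$. Put $R_\perp(A)=\max_{x\in A}|x\cdot\ell|$, with $R_\perp(\emptyset)=0$. Apply Proposition \ref{main}(b) with $\iota=1$ in the directions $\ell$ and $-\ell$, integrate in time, and let $\Lambda\uparrow\infty$. Then $h(r)\uparrow\theta(r-3r_0)^+$, and monotone convergence gives
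\begin{equation}\label{davies}
\norm{e^{\theta R_\perp}P_tu}\le Ce^{C\theta^2t}\norm{e^{\theta R_\perp}u},\qquad u\in\cC,\ \theta\le\theta_0 .
\end{equation}
Put $W_T=\exp(R_\perp/\sqrt T)$ for $T\ge T_0=1\vee4\theta_0^{-2}$. The next lemma says that a function of width $\sqrt T$ loses most of its norm over times much longer than $T$.

\begin{lemma}\label{damping}
There is a sequence $\eta(j)\to0$ such that $\norm{P_{jT}f}\le\eta(j)\norm{W_Tf}$ for all $j\ge0$, all $T\ge T_0$ and all $f\in\cC$ with $\nu(f)=0$.
\end{lemma}

\begin{proof}
Assume $\norm{W_Tf}=1$, and let $t\ge T$ and $\lambda\ge1$. By \eqref{davies}, $\norm{W_tP_tf}\le C$. Hence
\[
\norm{\one\{R_\perp>\lambda\sqrt t\}P_tf}^2\le Ce^{-2\lambda}.
\]
A nonempty set with $|R_\ell|>K$ has $R_\perp>K$. So Lemma \ref{window} with $K=\lambda\sqrt t$ and $\e=1$ gives
\[
\norm{P_tf}^2\le Ce^{-2\lambda}+C\lambda^2t\,\cD(P_tf).
\]
Divide by $t$ and integrate over $[T,jT]$. By \eqref{energy}, $\norm{P_tf}$ is nonincreasing and $\int_0^\infty\cD(P_tf)\,dt\le\frac12$. Therefore
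\[
\norm{P_{jT}f}^2\le Ce^{-2\lambda}+C\lambda^2/\log j .
\]
Take $\lambda=(\log j)^{1/4}$ for $j\ge3$, and $\eta(j)=1$ for $j\le2$.
\end{proof}

\begin{proof}[Proof of \eqref{subdiff}]
Let $a(T)=\norm{W_TU_T}^2$. This is finite by \eqref{davies}. Fix an integer $M\ge4$ and write
\[
U_{MT}=\sum_{j=0}^{M-1}u_j,\qquad u_j=P_{jT}U_T=\int_{jT}^{(j+1)T}P_sV\,ds .
\]
Abbreviate $W=W_{MT}$. By \eqref{davies}, $\norm{W^2u_j}\le C\norm{W^2U_T}\le Ca(T)^{1/2}$. The Schwarz inequality and Lemma \ref{damping} then give
\begin{equation}\label{piece}
\norm{Wu_j}^2\le\norm{u_j}\,\norm{W^2u_j}\le C\eta(j)\,a(T),
\end{equation}
with $C$ independent of $M$ and $T$.

Next we show that the $u_j$ are nearly orthogonal. For $1\le j<M$ put
\[
\Pi_j=\one\{c_*(j-1)T\le R_+\le c_*(j+2)T\}.
\]
Proposition \ref{front} with $\e=c_*/M$ gives $\norm{(1-\Pi_j)u_j}\le C_MTe^{-c_MT^{1/10}}$. By \eqref{davies}, $\norm{W^2u_j}\le CT$. Another application of the Schwarz inequality shows that $\norm{W(1-\Pi_j)u_j}\to0$ as $T\to\infty$. Each level lies in at most four of the intervals that define the $\Pi_j$. Hence
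\[
\Bigl\lVert W\sum_{j=1}^{M-1}\Pi_ju_j\Bigr\rVert^2\le4\sum_{j=1}^{M-1}\norm{Wu_j}^2 .
\]
Combine these bounds with \eqref{piece}. We find a constant $C_1$, independent of $M$, and a time $T_1=T_1(M)\ge T_0$ such that
\[
a(MT)\le C_1\,a(T)\sum_{j=0}^{M-1}\eta(j)+1\qquad\text{for }T\ge T_1 .
\]

Since $\eta(j)\to0$, we can fix $M$ so that $C_1\sum_{j<M}\eta(j)\le M/2$. Iteration gives $a(M^iT_1)\le C(M/2)^i$. Thus $\norm{U_T}^2\le CT^{1-2\delta}$ for $T=M^iT_1$, where
\[
\delta=\frac{\log2}{2\log M}\le\frac14 .
\]
For general $t$, expand $\lfloor t/T_1\rfloor$ in base $M$ and use $\norm{U_{s+s'}}\le\norm{U_s}+\norm{U_{s'}}$.
\end{proof}

\begin{remark}\label{dim1}
Both conclusions of Theorem \ref{quenched} fail when $d=1$. Differentiating $E(X_t)=(1-\rho)mt$ in $\rho$ gives $\sum_x\hat U_t(\{x\})=-\sqrt\chi\,mt$. By finite speed of propagation, the sites with $|x|>Ct$ contribute $o(1)$ to this sum. The Schwarz inequality then gives $\norm{U_t}^2\ge ct$ for large $t$. On the other hand, an almost sure CLT with centering $tv$ would, together with \eqref{max}, force $\norm{U_t}^2=o(t)$.
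\end{remark}

\section{The almost sure invariance principle}\label{qsec}

That a subdiffusive quenched mean implies an almost sure CLT is the principle behind \cite{DL,RS}. The estimates of Section \ref{avsec} allow a short direct proof.

\begin{proof}[Completion of the proof of Theorem \ref{quenched}]
For an integer $n$ let $q=\lfloor n^{1-\delta}\rfloor$. For $j\ge1$ put
\[
Y_j=X_{jq}-X_{(j-1)q}-qv,\qquad Y_j^*=\sup_{t\le q}|X_{(j-1)q+t}-X_{(j-1)q}-tv|,\qquad A_j=U_q(\xi_{(j-1)q}).
\]
By the Markov property,
\[
M_n(t)=n^{-1/2}\sum_{j\le tn/q}(Y_j-A_j)
\]
is a martingale under each $P^\xi$. Fix $t>0$. Stationarity, \eqref{subdiff} and \eqref{max} give
\begin{align}
E\Bigl[n^{-1/2}\sum_{j\le tn/q}|A_j|\Bigr]&\le C_t\,n^{1/2}q^{-1/2-\delta},\label{q1}\\
E\Bigl[n^{-2}\sum_{j\le tn/q}(Y_j^*)^4\Bigr]&\le C_t\,q/n .\label{q2}
\end{align}
For $i\ne j$, the covariance of an entry of $Y_iY_i^{\mathsf T}$ and an entry of $Y_jY_j^{\mathsf T}$ is a fourth cumulant plus two products of covariances. It is $O(q)$ by \eqref{cum} and the statement after \eqref{defD}. For $i=j$ it is $O(q^2)$. Since $E(Y_jY_j^{\mathsf T})=q\kD+O(1)$, we get
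\begin{equation}\label{q3}
E\Bigl|n^{-1}\sum_{j\le tn/q}Y_jY_j^{\mathsf T}-t\kD\Bigr|^2\le C_t\,(q/n+1/q).
\end{equation}

Because $\delta\le1/4$, all three bounds are $O(n^{-\delta/4})$. They are summable along $n_i=i^{\lceil8/\delta\rceil}$. Hence for $\nu$-almost every $\xi$, the $P^\xi$-expectations of the variables in \eqref{q1}--\eqref{q3} tend to zero along $n_i$, for all rational $t$.

Fix such a $\xi$. Along $n_i$, the largest jump of $M_n$ on a bounded interval tends to zero in $L^1(P^\xi)$. The quadratic variation of $M_n$ at time $t$ tends to $t\kD$ in probability. By the martingale CLT \cite[Theorem 7.1.4]{EK}, $M_{n_i}$ converges to a Brownian motion with matrix $\kD$. By \eqref{q1} and \eqref{q2}, $B_{n_i}-M_{n_i}\to0$ in $P^\xi$-probability, uniformly on bounded intervals.

Finally, for $n_i\le T<n_{i+1}$ we have $B_T(t)=\sqrt{n_i/T}\,B_{n_i}(tT/n_i)$. Since $n_{i+1}/n_i\to1$ and the limit has continuous paths, the convergence holds as $T\to\infty$.
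\end{proof}

\appendix
\section{A two-site computation}\label{twosite}

Here we verify \eqref{I1}. The two terms of \eqref{gen} that belong to a bond $\{x,y\}$ add up to
\[
\sigma(y-x)\nabla_{xy}+\alpha(y-x)N_{xy},\qquad N_{xy}=(\xi(x)-\xi(y))\nabla_{xy}.
\]
The operator $N_{xy}$ acts only on the coordinates $x$ and $y$. It annihilates $1$ and $e_xe_y$. From $e_x^2=1+(1-2\rho)\chi^{-1/2}e_x$ we get
\[
N_{xy}e_x=-N_{xy}e_y=-2\sqrt\chi-(1-2\rho)(e_x+e_y)+2\sqrt\chi\,e_xe_y .
\]
Let $Z_x$ act on the coordinate $x$ by $Z_x1=0$ and $Z_xe_x=-2\sqrt\chi-(1-2\rho)e_x$. Put $S_{xy}=N_{xy}-Z_x+Z_y$. Then $S_{xy}1=0$ and
\begin{align*}
S_{xy}e_x&=-(1-2\rho)e_y+2\sqrt\chi\,e_xe_y,\\
S_{xy}e_y&=(1-2\rho)e_x-2\sqrt\chi\,e_xe_y,\\
S_{xy}(e_xe_y)&=-2\sqrt\chi\,(e_x-e_y).
\end{align*}
In particular $S_{xy}$ is skew-symmetric. Since $\sum_{y\in\Zs}\alpha(y-x)=\alpha(x)$, the first sum in \eqref{gen} equals, on local functions,
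\[
\sum_{\text{bonds}}\bigl(\sigma(y-x)\nabla_{xy}+\alpha(y-x)S_{xy}\bigr)+\sum_{z\in\cJ}\alpha(z)Z_z .
\]
The last sum commutes with $e^H$ by (L1), so it does not contribute to $I_1$.

For $A\not\ni x,y$, the operators $\nabla_{xy}$ and $S_{xy}$ annihilate $e_A$ and preserve the span of $e_{A\cup\{x\}}$, $e_{A\cup\{y\}}$ and $e_{A\cup\{x,y\}}$. If $x$ and $y$ have the same level, then $H$ is constant on this span and there is no contribution. If $x\cdot\ell<y\cdot\ell$, then $H$ takes one value on the last two vectors. This value exceeds the value on the first vector by $\gamma$. Conjugation by $e^H$ therefore changes the quadratic form of $\nabla_{xy}$ on the span by
\[
(e^\gamma+e^{-\gamma}-2)\,g_xg_y ,
\]
and that of $S_{xy}$ by
\[
(e^{-\gamma}-e^{\gamma})\,g_x\bigl[(1-2\rho)g_y-2\sqrt\chi\,g_{xy}\bigr].
\]
Summing over bonds and over $A$ gives \eqref{I1}.

\end{document}
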